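\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\def\PP{\mathbb P}\def\FF{\mathbb F}
\def\C{\mathcal C}\def\E{\mathcal E}\def\J{\mathcal J}\def\W{\mathcal W}
\def\ov{\overline}\def\wt{\widetilde}
\def\Aut{\operatorname{Aut}}\def\NS{\operatorname{NS}}
\def\Def{\operatorname{Def}}\def\reg{\mathrm{reg}}

\begin{document}

\title{Covers of singular O'Grady spaces and the Fischer group $U_6(2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quasi-\'etale covers of the singular symplectic varieties obtained by contracting divisors in O'Grady's ten-dimensional moduli spaces and in their deformations. We show that a cover attached to a Kummer configuration of sixteen divisors has a triality symmetry that does not descend. Combining this with the Golay code, we construct a projective irreducible symplectic tenfold, with terminal singularities and $b_2=3$, whose automorphisms acting trivially on $H^2$ form the simple group $U_6(2)$, of order $9{,}196{,}830{,}720$. The $693$ Fischer transpositions act as symplectic reflections, and the quotient by $21$ commuting ones has a crepant resolution of type OG10. This group has no faithful symplectic action on any known hyperk\"ahler manifold.
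\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

The local study of singular moduli spaces on K3 surfaces grew out of the search for new symplectic varieties. O'Grady \cite{OG99} found one by resolving such a space, and Kaledin, Lehn and Sorger \cite{KLS06} showed that for generic polarizations there is nothing further to resolve. Passing to covers gives nothing either, since the smooth loci are simply connected \cite{PR23}. On a wall the situation is different. Arbarello and Sacc\`a \cite{AS18}, \cite{AS23} describe these moduli spaces locally as quiver varieties, and prove that they are normal and irreducible away from totally semistable walls. The smooth locus of a quiver variety may have a nontrivial fundamental group. One is thus led to ask which symplectic varieties cover the singular moduli spaces, or more generally the contractions of their deformations.

The classical answers lead back to familiar objects. A K3 surface with sixteen nodes is covered by a torus \cite{Nik75}. The closest predecessor of this paper is the hyper-Kummer construction of Floccari \cite{Flo24} and Floccari--Fu \cite{FF26}. There the contraction of sixteen divisors on a sixfold of type $K3^{[3]}$ is covered by a sixfold of generalized Kummer type (see also \cite{MRS18}). Most of the new singular examples have instead come from quotients and from Lagrangian fibrations, as in \cite{Car26}, \cite{DKPW26}.

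We show that in dimension ten a cover produces something of a new kind. We contract $21$ divisors on a manifold of type OG10 and take the $(\ZZ/2)^9$-cover $Y$ prescribed by the shortened Golay code. The evident symmetries of $Y$ form an extension of $L_3(4)$ by $(\ZZ/2)^9$. Our main result, Theorem \ref{main}, says that \emph{$Y$ is an irreducible symplectic variety with terminal singularities and $b_2=3$, and its automorphisms acting trivially on $H^2$ form the simple group $U_6(2)=\mathrm{PSU}_6(\FF_4)$.} This group is $891$ times larger than the evident one. It is the member $Fi_{21}$ of Fischer's series of $3$-transposition groups \cite{Fis71}, and its transpositions are exactly the symplectic reflections it contains.

Since Mukai \cite{Muk88}, finite symplectic groups have been found and classified through their action on $H^2$; see \cite{MM23} for type OG10, and \cite{DO26} for automorphisms of singular varieties acting trivially on $H^2$. The group $U_6(2)$ is too large to arise in this way on any known manifold (Remark \ref{known}), and no Torelli theorem detects it on $Y$. The extra symmetries have to be constructed geometrically.

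In Section \ref{codes} we attach a cover to a configuration of orthogonal exceptional divisors, and we compute its second cohomology. In Section \ref{kummer} we describe such a cover explicitly, for a moduli space of pure dimension one sheaves on a Kummer surface. Section \ref{triality} contains the main point, an extra reflection of this cover. It comes from a correspondence between curves of genus five, in the spirit of Donagi's tetragonal construction \cite{Don81}. We obtain the correspondence from an identity known in the theory of elliptic integrable systems \cite{KH97}, \cite{Cha19}. In Section \ref{golay} we deform until five more divisors appear, and we lift the extra symmetry. In Section \ref{group} we identify the resulting group; this last step uses the classification of finite simple groups.

\begin{rem}
The variety $Y$ is singular (Remark \ref{sing}). We do not obtain a new smooth hyperk\"ahler manifold, and we do not determine the singularities of $Y$ beyond showing that they are terminal.
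\end{rem}

\section{Notation}\label{notation}

All varieties are complex. A finite surjective morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension one. A projective variety with symplectic singularities and symplectic form $\sigma$ is \emph{irreducible symplectic} if $\sigma$ generates the algebra of reflexive forms of each of its quasi-\'etale covers. For such a variety $V$, we let $\Aut_0(V)$ be the group of automorphisms acting trivially on $H^2(V,\QQ)$. It is finite, since it preserves a polarization and $V$ has no vector fields. A \emph{reflection} is a symplectic involution whose fixed locus has a component of codimension two.

Let $X$ be a projective manifold of type OG10. With its Beauville--Bogomolov form $q$, the group $H^2(X,\ZZ)$ is isometric to $\Lambda=U^3\oplus E_8(-1)^2\oplus A_2(-1)$, and
\begin{equation}\label{fujiki}
\int_X\lambda^{10}=945\,q(\lambda)^5,\qquad \int_Xc_2(X)\lambda^8=5040\,q(\lambda)^4 .
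\end{equation}
The first formula is in \cite{Rap08}. The second is read off from $\chi(X,\lambda)=\binom{q(\lambda)/2+6}{5}$ \cite{RO24}. We use the following facts.

\smallskip
{\bf A)} A \emph{root} is a class in $\NS(X)$ of square $-2$, or of square $-6$ and divisibility $3$. The classes of the prime divisors of negative square form a system of simple roots. They bound a chamber $\mathcal F$ of the positive cone \cite{Mar11}, \cite{Mar13}, \cite[Section 3]{MO20}. An integral class $h\in\ov{\mathcal F}$ with $q(h)>0$ is nef on some birational model of $X$ \cite{MZ13}. There it defines a birational contraction $X\to\ov X$, whose exceptional divisors are the simple roots orthogonal to $h$. The contracted curves span a subspace of $\NS(X)_\QQ$ generated by classes of square at least $-24$ \cite{MO20}. Its orthogonal complement is $H^2(\ov X,\QQ)$ \cite{BL21}.

\smallskip
{\bf B)} Birational self-maps of $X$ act faithfully on $H^2(X,\ZZ)$ \cite{MW17}. Every orientation preserving Hodge isometry that preserves $\mathcal F$ is induced by one of them \cite{Mar11}, \cite{Ono22}.

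\smallskip
{\bf C)} An irreducible symplectic variety $V$ has a universal locally trivial deformation. The period map identifies its base $\Def^{\rm lt}(V)$ with an open subset of the smooth quadric $\{q=0\}\subset\PP H^2(V,\CC)$ \cite{BL22}. Hence a finite group $\Gamma$ of symplectic automorphisms acts fibrewise over the locus of $\Gamma$-invariant periods. Averaging vector fields shows that the family is $\Gamma$-equivariantly locally trivial over that locus. The smooth loci of the fibres are diffeomorphic \cite{AV21}. If $V=\ov X$ is as in A), then the resolution $X\to\ov X$ deforms over $\Def^{\rm lt}(\ov X)$ \cite{BL21}.

\section{Codes and quasi-\'etale covers}\label{codes}

\subsection{The cover attached to a configuration}\label{config}
Let $h$ be a nef class on $X$ with $q(h)>0$, and let $X\to\ov X$ be its contraction. Assume that the roots orthogonal to $h$ are $\pm e_1,\dots,\pm e_k$, where $(e_i,e_j)=-2\delta_{ij}$. We choose the signs so that $e_i$ is the class of a prime divisor $E_i$.

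The images $Z_i\subset\ov X$ of the $E_i$ are the components of codimension two of the singular locus. Dynkin diagrams are connected and the $e_i$ are orthogonal, so the $Z_i$ are distinct and have transversal type $A_1$ or $A_2$. The general fibre of $E_i\to Z_i$ has the primitive class $(e_i,-)$ \cite{Mar13}, so it is not a sum of two homologous curves. Thus the type is $A_1$.

Define a binary code
$$
\C=\Big\{c\subset\{1,\dots,k\}\ \Big|\ \tfrac12\sum_{i\in c}e_i\in H^2(X,\ZZ)\Big\}\subset\FF_2^k .
$$
The class attached to $c$ has square $-|c|/2$, which is even and different from $-2$. So every nonzero word has weight at least $8$.

The smooth locus $\ov X^{\reg}$ differs from $X\smallsetminus\bigcup E_i$ in codimension at least two. The exact sequence $H_2(X,\ZZ)\to\ZZ^k\to H_1(\ov X^{\reg},\ZZ)\to0$ identifies the last group with $A=\operatorname{Hom}(\C,\pm1)$. Let
$$
Y\longrightarrow \ov X=Y/A
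$$
be the corresponding quasi-\'etale cover. The element $r_i\in A$ given by the $i$-th coordinate fixes the preimage of $Z_i$ pointwise. \emph{We assume that the $r_i$ are nontrivial and pairwise distinct, and that $k>0$.}

\begin{prop}\label{isv}
The varieties $\ov X$ and $Y$ are irreducible symplectic. The singular locus of $Y$ has codimension at least four, so $Y$ is terminal.
\end{prop}

\begin{proof}
As $r_i\ne1$, the variety $Y$ is smooth over the general point of $Z_i$. So it is smooth in codimension two, and the second sentence follows from \cite{Nam01}.

By the decomposition theorem \cite{GGK19}, \cite{HP19}, there is a Galois quasi-\'etale cover $Z\to\ov X$, with group $\Gamma$, which is a product of an abelian variety and of irreducible symplectic varieties having no further quasi-\'etale covers. The group $\Gamma$ permutes the factors and $h^{2,0}(\ov X)=1$. So $Z$ is irreducible symplectic, or abelian, or a product of five surfaces permuted transitively. We must exclude the last two cases.

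By (\ref{fujiki}), $Z_i\cdot h^8=-\frac12E_i^2h^8=105\,q(h)^4$. The degree of the orbifold second Chern class of $\ov X$ is therefore
$$
c_2(X)h^8-\tfrac32\sum_i Z_i\cdot h^8=\tfrac{315}{2}(32-k)\,q(h)^4 .
$$
It is positive because $k\le21$. So $Z$ is not abelian.

Suppose that $Z$ is a product of five surfaces. As $X$ is simply connected, $\Gamma$ is generated by the reflections that fix the components of the preimages of the $Z_i$. A reflection either preserves all the factors, or exchanges two of them and is the identity on the others. In the second case its fixed locus is irreducible. It follows that $\Gamma\to\mathfrak S_5$ is onto. Two reflections lying over transpositions $(ab)$ and $(bc)$ have a product of order three, so they are conjugate. Hence all reflections of the second kind are conjugate, and they lie over a single $Z_i$. The sign character of $\Gamma$ is then a word of weight one, which is impossible.
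\end{proof}

\subsection{The second cohomology of the cover}

\begin{prop}\label{h2}
$H^2(Y,\QQ)=H^2(\ov X,\QQ)$.
\end{prop}

\begin{proof}
Suppose that $A$ acts on a class $\alpha\neq0$ through a nonzero word $c$. Choose $i\ne j$ in $c$ and set $z=r_ir_j$. Then $z^*\alpha=\alpha$ and $r_i^*\alpha=-\alpha$.

By (\ref{fujiki}) we have $E_i^2E_j^2h^6\neq0$. So the preimage of $Z_i\cap Z_j$ has a component $W$ of dimension at least six. If $W$ meets $Y^{\reg}$, then $r_i$ and $r_j$ act at its general point as reflections in orthogonal planes, and $W$ is a six-dimensional component of the fixed locus of $z$. Otherwise $W$ is a six-dimensional component of the singular locus. In both cases, by C), $W$ deforms over the $z$-invariant part of $\Def^{\rm lt}(Y)$.

The sixth power of a $(2,0)$-class vanishes on a sixfold. Hence the polynomial $\beta\mapsto\int_W\beta^6$ on $H^2(Y,\CC)^z$ is divisible by the nondegenerate, irreducible form $q$. This polynomial is not zero, as $h$ is ample on $Y$. Since $r_i$ fixes $W$ pointwise, we have $\alpha|_W=0$. So the polynomial is invariant under translation by $\CC\alpha$, and so is its factor $q$. This contradicts the nondegeneracy of $q$.
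\end{proof}

To compare fixed loci on different models we will need the following observation.

\begin{lem}\label{transfer}
Let $W\subset X$ be an irreducible subvariety of dimension eight on which $\sigma$ is generically nondegenerate. Every birational map from $X$ to a manifold of type OG10 is an isomorphism at the general point of $W$. The image of $W$ has dimension eight under a birational contraction, and at least four under a Lagrangian fibration.
\end{lem}

\begin{proof}
The form $\sigma^4$ shows that $W$ is not uniruled. The birational map is a composition of flops, whose exceptional loci have uniruled components of codimension at least two. This gives the first assertion. For a contraction, $\sigma|_W$ is generically pulled back from the image of $W$ \cite{Kal06}. For a Lagrangian fibration, all the fibres are isotropic \cite{Mat00}.
\end{proof}

\section{A moduli space on a Kummer surface}\label{kummer}

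\subsection{The Lagrangian fibration}
Fix a very general quartic $g(t)$ and very general numbers $a_1,a_2,a_3$. Let $S$ be the K3 surface with Weierstrass equation
$$
y^2=(x-a_1g(t))(x-a_2g(t))(x-a_3g(t)).
$$
It is the Kummer surface of $\E\times\E'$. Here $\E=\CC/(\ZZ+\tau\ZZ)$ is the double cover of the $t$-line branched at the roots of $g$, and $\xi=x/g$ presents $\E'$ as a double cover of $\PP^1$ branched at $a_1,a_2,a_3,\infty$. We index the half periods of $\E$ by
$$
\omega_\alpha=\tfrac12(\alpha_1+\alpha_2\tau),\qquad\alpha\in\{0,1\}^2 .
$$

The elliptic fibration over the $t$-line has a zero section $O$, a fibre class $F$, and four fibres of type $I_0^*$. We have $\NS(S)=\langle O,F\rangle\oplus R$, where $R$ has rank $16$, discriminant $16$ and root system $D_4^4$.

Set $H=O+2F$ and $v=2(0,H,-2)$. Let $\wt M$ be the symplectic resolution of the moduli space of sheaves with Mukai vector $v$, for a $v$-generic polarization, and let $\Sigma$ be its exceptional divisor. The manifold $\wt M$ is of type OG10 and $q(\Sigma)=-6$. Moreover $H^2(\wt M,\ZZ)$ is generated by $v^\perp\oplus\ZZ\Sigma$ and $\frac12(\lambda+\Sigma)$, for any $\lambda\in v^\perp$ of divisibility two \cite{PR13}, \cite[Section 1]{MO20}. The support map
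$$
\pi:\wt M\longrightarrow|2H|=\PP^5
$$
is a Lagrangian fibration, and $f=\pi^*\mathcal O(1)$ is the class $\pm(0,0,1)$. Over the smooth curves, $\pi$ is the relative Jacobian $\J$ of degree zero.

The members of $|2H|$ have equations $d\cdot x=p(t)$, with $d\in\CC$ and $\deg p\le4$. Dividing by $g$, we write them in terms of $\pm(z,\zeta)\in(\E\times\E')/\pm1$ as
\begin{equation}\label{curve}
d\cdot\xi(\zeta)=c+\sum_\alpha b_\alpha\,\wp(z+\omega_\alpha).
\end{equation}
Let $B\cong(\CC^*)^4\times\CC$ be the complement of the five hyperplanes $b_\alpha=0$ and $d=0$. The curves parametrized by $B$ are integral outside a subset of codimension two. The general one, $C$, is hyperelliptic of genus five. Its Weierstrass points fall into three sets $\W_1,\W_2,\W_3$ of four points, where $\W_k$ is given by $p=da_kg$.

\subsection{The reducible fibres}

\begin{lem}\label{fibres}
We have
$$
\pi^*\{b_\alpha=0\}=2D_\alpha+\sum_{j=1}^4E_{\alpha j},\qquad \pi^*\{d=0\}=\Sigma_0+2\Sigma_1+\Sigma .
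$$
All components other than $\Sigma$ have square $-2$. Those of the first divisor form a diagram $\wt D_4$ with centre $D_\alpha$. In the second, $(\Sigma_0,\Sigma_1)=1$, $(\Sigma_1,\Sigma)=3$ and $(\Sigma_0,\Sigma)=0$. The degree of the Stein factorization over $\{d=0\}$ is divisible by three for $\Sigma$, and equal to one for $\Sigma_0$. The pullback of any other prime divisor of $\PP^5$ is prime.
\end{lem}

\begin{proof}
The last assertion holds because compactified Jacobians of integral planar curves are integral. The class $(0,O,0)$ has divisibility two in $v^\perp$. Therefore
$$
(f^\perp\cap\NS(\wt M))/\ZZ f=\langle O,\tfrac12(O+\Sigma)\rangle\oplus R=A_2(-1)\oplus R .
$$
The roots orthogonal to $f$ project onto a root system $G_2\oplus D_4^4$. The roots above a given one form a coset of $\ZZ f$ if the square is $-2$, and a coset of $3\ZZ f$ if it is $-6$. As $f$ is nef, the simple roots orthogonal to $f$ form a basis of this affine root system, which is of type $D_4^{(3)}\oplus(D_4^{(1)})^4$.

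This gives five divisors of class $f$ with the stated shapes. They are the pullbacks of five hyperplanes, necessarily those in the complement of $B$. The divisor $\Sigma$ dominates $\operatorname{Sym}^2|H|$, where $|H|=O+|2F|$. The sum map from $\operatorname{Sym}^2|H|$ to $2O+|4F|=\{d=0\}$ has degree three.

Finally, over the generic point of $\{d=0\}$ the zero section meets a component of multiplicity one with geometrically irreducible generic fibre. This component can only be $\Sigma_0$.
\end{proof}

The sixteen divisors $E_{\alpha j}$ are pairwise orthogonal. Let $N_0$ be the saturation of the lattice that they span. Choose a general integral class in the face $\ov{\mathcal F}\cap N_0^\perp$. By A), it defines a contraction $X_0\to\ov X_0$ of a birational model of $\wt M$. The exceptional divisors are the $E_{\alpha j}$, and $H^2(\ov X_0,\QQ)=N_0^\perp\otimes\QQ$. We denote the code and the cover of Subsection \ref{config} by $\C_0$ and $Y_0\to\ov X_0=Y_0/A_0$.

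\subsection{The cover}
Identify $H_1(C,\FF_2)$ with the group of even sets $I$ of Weierstrass points, modulo complementation. The parities of the three numbers $|I\cap\W_k|$ define a monodromy invariant homomorphism
$$
\chi:H_1(C,\ZZ)\longrightarrow\FF_2^3 ,
$$
whose image has order four. The lattice $\ker\chi$ defines an isogeny $\wt J(C)\to J(C)$ with kernel $(\ZZ/2)^2$.

Let $\wt\PP=\PP(1,1,1,1,2,2)$, with coordinates $(u_\alpha,c,d)$, be the $(\ZZ/2)^3$-cover of $\PP^5$ given by $b_\alpha=u_\alpha^2$. Let $\wt\J$ be the family of the abelian varieties $\wt J(C)$ over an open subset of $\wt\PP$.

\begin{lem}\label{model}
The code $\C_0$ is the first order Reed--Muller code of length $16$. The variety $Y_0$ is birational to $\wt\J$ over $\wt M$.
\end{lem}

\begin{proof}
The double covers $\sqrt{b_\alpha/b_\beta}$ of $\wt M$ are branched only along the $E_{\alpha j}$, by Lemma \ref{fibres}.

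Consider a double cover defined by $\chi$, with branch divisor $\Delta$. It is \'etale over $\J$ and split along the zero section. So $\Delta$ consists of components of the five reducible divisors, and omits those met by the zero section. In particular it omits $\Sigma_0$ and, for each $\alpha$, one of the $E_{\alpha j}$. The class of $\Delta$ is divisible by two. Pairing it with the omitted components shows that $\Delta$ contains neither $D_\alpha$ nor $\Sigma_1$. Pairing it with $\Sigma_1$ then shows that it does not contain $\Sigma$.

Thus $\wt\J\to\J$ is a $(\ZZ/2)^5$-cover branched only along the $E_{\alpha j}$, and $\dim\C_0\ge5$. A binary code of length $16$ and minimum weight at least $8$ has dimension at most five, with equality only for the Reed--Muller code.
\end{proof}

In particular $N_0$ is the Kummer lattice, and Section \ref{codes} applies to $Y_0$.

\begin{lem}\label{nodouble}
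$Y_0^{\reg}$ has no connected \'etale double cover.
\end{lem}

\begin{proof}
Since $H_1(\ov X_0^{\reg},\ZZ)=A_0$, it suffices to show that every finite $2$-group $\Gamma$ which is a quotient of $\pi_1(\ov X_0^{\reg})=\pi_1(\wt M\smallsetminus\bigcup E_{\alpha j})$ is abelian.

Let $B'\subset B$ be the locus of smooth curves. Then $\Gamma$ is a quotient of $\pi_1(\J)=H_1(C,\ZZ)\rtimes\pi_1(B')$. Let $Q\subset\Gamma$ be the image of $H_1(C,\ZZ)$. The zero section extends over all integral curves. So $\pi_1(B')\to\Gamma$ factors through $\pi_1(B)=\ZZ^4$, which is generated by small loops $m_\alpha$ around $\{b_\alpha=0\}$. We have to show that the $m_\alpha$ act trivially on $Q$.

A small loop around the locus where two points of $\W_k$ collide is trivial in $\pi_1(B)$, so it acts trivially on $Q$. On the Weierstrass points it acts as a transposition, and every transposition of $\W_k$ arises in this way. Hence all pairs contained in one $\W_k$ map to zero in $Q/2Q$. In other words, $H_1(C,\ZZ)\to Q/2Q$ factors through $\chi$.

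At a general point of $\{b_\alpha=0\}$ three Weierstrass points come together, one from each $\W_k$, and the other nine stay apart. The loop $m_\alpha$ fixes the cycles lying over arcs that join two of these nine points and avoid the point of collision. These cycles generate the image of $\chi$. So they generate $Q/2Q$, and therefore $Q$.
\end{proof}

\section{Triality}\label{triality}

\subsection{An identity of elliptic functions}
For $u\in\CC^4$ set
$$
\phi_u(z)=\sum_\alpha u_\alpha^2\,\wp(z+\omega_\alpha),\qquad
u^\vee_\beta=\tfrac12\sum_\alpha(-1)^{\langle\alpha,\beta\rangle}u_\alpha ,
$$
where $\langle\alpha,\beta\rangle=\alpha_1\beta_2+\alpha_2\beta_1$. The map $u\mapsto u^\vee$ is an orthogonal involution. Let $\vartheta$ be the odd theta function of $\E$, and set
$$
\Phi(z,\mu)=\frac{\vartheta'(0)\,\vartheta(z+\mu)}{\vartheta(z)\,\vartheta(\mu)},\qquad
\Psi_u(z,w)=\sum_\alpha u_\alpha\, e^{2\pi i\alpha_2w}\,\Phi(z+\omega_\alpha,2w).
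$$
The following identity is known \cite{KH97}, \cite{Cha19}. We include its short proof.

\begin{lem}\label{identity}
We have $\Psi_u(-z,-w)=-\Psi_u(z,w)$ and
$$
\Psi_u(z,w)\,\Psi_u(z,-w)=\phi_u(z)-\phi_{u^\vee}(w).
$$
\end{lem}

\begin{proof}
The function $\Phi$ is symmetric and odd, and has residue $1$ at $z=0$. It satisfies $\Phi(z+1,\mu)=\Phi(z,\mu)$ and $\Phi(z+\tau,\mu)=e^{-2\pi i\mu}\Phi(z,\mu)$. This gives the first formula. It also shows that $\Psi_u$ has period $1$ in both variables, is multiplied by $e^{-4\pi iw}$ under $z\mapsto z+\tau$, and is multiplied by $e^{-4\pi iz}$ under $w\mapsto w+\tau$. Moreover
\begin{equation}\label{shift}
\Psi_u(z,w+\omega_\beta)=e^{-2\pi i\beta_2z}\,\Psi_{\epsilon_\beta u}(z,w),\qquad(\epsilon_\beta u)_\alpha=(-1)^{\langle\alpha,\beta\rangle}u_\alpha .
\end{equation}
The poles of $\Psi_u$ are simple. The residue is $u_\alpha e^{2\pi i\alpha_2w}$ at $z=-\omega_\alpha$, and $u_\beta^\vee e^{-2\pi i\beta_2z}$ at $w=\omega_\beta$.

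The product $\Psi_u(z,w)\Psi_u(z,-w)=-\Psi_u(z,w)\Psi_u(-z,w)$ is therefore even and elliptic in each variable, with the same polar parts as $\phi_u(z)-\phi_{u^\vee}(w)$. The difference is a constant $\kappa(u)$, quadratic in $u$. By (\ref{shift}) we have $\kappa(\epsilon_\beta u)=\kappa(u)$, so $\kappa$ is diagonal. It vanishes on the coordinate vectors, because $\Phi(z,\mu)\Phi(z,-\mu)=\wp(z)-\wp(\mu)$ and $4\wp(2w)=\sum_\beta\wp(w+\omega_\beta)$.
\end{proof}

\subsection{The correspondence}
Let $C$ and $C^\vee$ be the curves (\ref{curve}) attached to a general point $(u,c,d)\in\wt\PP$ and to $(u^\vee,c,d)$. For general $z$, the function $\Psi_u(z,-)$ has four zeros on $\E$. Together with their negatives, they are the eight solutions of $\phi_{u^\vee}(w)=\phi_u(z)$. So the rule
$$
(z,\zeta)\longmapsto\sum_{\Psi_u(z,w)=0}(w,\zeta)
$$
is a correspondence of bidegree $(4,4)$ from $C$ to $C^\vee$, depending algebraically on the point of $\wt\PP$. It induces a homomorphism $\gamma:J(C)\to J(C^\vee)$. The transposed correspondence induces the dual homomorphism $\gamma^t$.

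\begin{prop}\label{theta}
We have $\gamma^t\gamma=4$, and $\frac12\gamma$ induces an isomorphism of polarized abelian varieties $\wt J(C)\to\wt J(C^\vee)$.
\end{prop}

\begin{proof}
Fix a general $\zeta$. Let $(\pm z_i,\zeta)$ and $(\pm w_j,\zeta)$, $1\le i,j\le4$, be the points of $C$ and $C^\vee$ over $\xi(\zeta)$. Define signs $m_{ij}$ by $\Psi_u(z_i,m_{ij}w_j)=0$. Set $\delta_i=(z_i,\zeta)-(-z_i,\zeta)$ and $\delta_j^\vee=(w_j,\zeta)-(-w_j,\zeta)$. Then
$$
\gamma\delta_i=\sum_jm_{ij}\delta_j^\vee,\qquad\gamma^t\delta_j^\vee=\sum_im_{ij}\delta_i .
$$

As $\xi$ moves, the monodromy acts on the $z_i$ by signed permutations, and these commute with the symmetric matrix $mm^t$. The function $p/g$ is a general rational function of degree four. So the monodromy group is generated by signed transpositions, coming from its six critical values, and it is transitive on the four axes. It contains $-1$, which is the monodromy at $\xi=\infty$. Hence it acts irreducibly on $\RR^4$, and $mm^t$ is a scalar. Its diagonal entries are $4$. The classes $\delta_i$ generate $J(C)$ as $\zeta$ varies, so $\gamma^t\gamma=4$.

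Thus $\frac12\gamma$ is a symplectic isomorphism on rational homology, with inverse $\frac12\gamma^t$. The correspondence sends each point of $\W_k$ to the sum of the four points of $\W_k^\vee$. So, modulo two,
$$
\gamma(I)=\sum_k|I\cap\W_k|\cdot\W_k^\vee .
$$
This vanishes if and only if the three numbers $|I\cap\W_k|$ have the same parity. As $|I|$ is even, they are then all even. Hence $\ker\chi$ consists exactly of the integral classes whose image under $\frac12\gamma$ is integral. The same holds for $C^\vee$ and $\frac12\gamma^t$. Therefore $\frac12\gamma$ identifies the two lattices $\ker\chi$.
\end{proof}

\subsection{The extra reflection}
By Lemma \ref{model} and Proposition \ref{theta}, there is a birational self-map $\theta$ of $Y_0$ covering $(u,c,d)\mapsto(u^\vee,c,d)$.

We also need a more obvious symmetry. Translation by a nonzero half period of $\E$ is a symplectic involution of $S$ preserving $H$. It induces a symplectic birational involution $\iota$ of $Y_0$. This involution normalizes $A_0$ and exchanges the $u_\alpha$ in two pairs.

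\begin{theorem}\label{extra}
The group $\Aut_0(Y_0)$ contains $A_0$, $\iota$, and a reflection $s$ that does not normalize $A_0$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the group of birational maps generated by $A_0$, $\iota$ and $\theta$. Its action on $\wt\PP$ comes from linear maps of $u$ that permute the $24$ vectors given by the coordinate vectors, their negatives, and $\frac12(\pm1,\pm1,\pm1,\pm1)$. On the general fibre of $\wt\J$, each element of $\Gamma$ is an isomorphism of polarized abelian varieties followed by a translation of order at most two. So $\Gamma$ is finite. As $Y_0$ is terminal with trivial canonical class, $\Gamma$ acts by isomorphisms in codimension one.

The group $\Gamma$ permutes the prime divisors of $Y_0$ that dominate $\{d=0\}\subset\wt\PP$. By Lemma \ref{fibres}, those over $\Sigma_1$ are the ones of multiplicity two. Among the others, those over $\Sigma$ are the ones whose Stein factorization has degree divisible by three, since the Galois covers involved have degree a power of two. So $\Gamma$ preserves the pullbacks of $\Sigma_0$, $\Sigma_1$ and $\Sigma$.

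It also preserves the sum of the $\Gamma$-translates of an ample divisor. This class is $A_0$-invariant, hence comes from $\ov X_0$, and it is positive on the general fibre. The four classes are therefore a basis of the four-dimensional space $\NS(\ov X_0)_\QQ=(\NS(\wt M)/N_0)_\QQ$. In particular $\Gamma$ fixes an ample class, so it acts regularly on $Y_0$. Its symplectic elements fix the transcendental part of $H^2$ as well. By Proposition \ref{h2} they belong to $\Aut_0(Y_0)$.

Let $r\in A_0$ be the reflection attached to one of the divisors over $\{b_0=0\}$, and set $s=\theta r\theta^{-1}$. On the coordinates $u$, the element $r$ changes the sign of $u_0$, and $s$ is the reflection in $(1,1,1,1)$. So $srs^{-1}$ is the reflection in $(1,-1,-1,-1)$. It is not diagonal, and hence $srs^{-1}\notin A_0$.
\end{proof}

\begin{lem}\label{iota}
The fixed locus of $\iota$ on $\ov X_0$ has dimension less than eight.
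\end{lem}

\begin{proof}
The involution $\iota$ preserves none of the hyperplanes $b_\alpha=0$. So it preserves no eight-dimensional component of the singular locus. By Lemma \ref{transfer}, an eight-dimensional fixed component meeting the smooth locus would give a pointwise fixed subvariety of $|2H|$ of dimension at least four. But the fixed locus of $\iota$ in $|2H|$ is $\PP^3\sqcup\PP^1$.
\end{proof}

\section{From sixteen to twenty-one divisors}\label{golay}

\subsection{The lattice}
We refer to \cite[Chapters 10, 11, 16]{CS99} for the Golay code. Fix three of its $24$ coordinates. The other $21$ form a projective plane $\Pi$ over $\FF_4$, whose lines come from the octads through the three. The pointwise stabilizer of the three in $M_{24}$ is $L_3(4)$.

Let $\C\subset\FF_2^\Pi$ be the code of Golay words that vanish at the three coordinates. It has dimension nine, and its dual has minimum weight five. Fix a line $\ell\subset\Pi$. The words of $\C$ disjoint from $\ell$ form a Reed--Muller code $\C_0$. Restriction identifies $\C/\C_0$ with the even subsets of $\ell$.

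Let $N$ be the lattice generated by orthogonal vectors $e_p$ of square $-2$, for $p\in\Pi$, and by the half sums over the words of $\C$. It is the orthogonal complement of $\langle-2\rangle^3$ in the negative definite Niemeier lattice with root system $A_1^{24}$.

Set $T=\langle2\rangle\oplus A_2(2)$. The $2$-part of the discriminant form of $T$ is isomorphic to the discriminant form of $\langle-2\rangle^3$. Indeed, each is the orthogonal sum of an element of square $\frac12$ and a plane whose nonzero elements have square $1$. Gluing $N$ and $T$ gives an even lattice of signature $(3,21)$ with discriminant group of order three. By \cite{Nik79} it is $\Lambda$. So we regard $N$ and $T=N^\perp$ as primitive sublattices of $\Lambda$.

The saturation of the span of the $e_p$, $p\notin\ell$, is a Kummer lattice. All primitive embeddings of this lattice in $\Lambda$ are equivalent, by \cite[Theorem 1.14.2]{Nik79}. Indeed, the two discriminants are coprime, and the complement is indefinite of rank eight with a discriminant group of length six. So we can mark $X_0$ in such a way that the $E_{\alpha j}$ have the classes $e_p$, $p\notin\ell$. Then $N_0\subset N$ and $T\subset N_0^\perp$.

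\subsection{The deformation}
By C) and Theorem \ref{extra}, the group generated by $A_0$, $\iota$ and $s$ acts faithfully on all small locally trivial deformations $Y_t$ of $Y_0$, and it acts trivially on $H^2(Y_t,\QQ)$. By Proposition \ref{h2}, the quotients $\ov X_t=Y_t/A_0$ form the universal locally trivial deformation of $\ov X_0$. They have resolutions $X_t$ of type OG10, with exceptional divisors $E_p$, $p\notin\ell$. The periods of the $X_t$ fill an open set $\Omega'$ in the space $\Omega$ of oriented positive planes in $N_0^\perp\otimes\RR$. For small $t$, Lemma \ref{nodouble} holds for $Y_t$ by C), and Lemma \ref{iota} holds for $\ov X_t$ by semicontinuity.

The isometries of $\Lambda$ that fix $N_0$ pointwise form a subgroup of finite index in the orthogonal group of $N_0^\perp$, which has signature $(3,5)$. Under such a group, the orbit of a positive plane containing no nonzero rational vector is dense in $\Omega$ \cite{Ver17}, \cite{BL21}. A very general plane in $T\otimes\RR$ is of this kind. So, after changing the marking, $\Omega'$ contains planes lying in $T\otimes\RR$, and hence a rational one. \emph{We fix $t$ with such a period.}

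Let $h\in T$ be a nonzero vector orthogonal to the period. Then $X_t$ is projective and $\NS(X_t)_\QQ=N_\QQ\oplus\QQ h$. We take $h$ in the positive cone.

\begin{claim}
After changing the marking by a Hodge isometry that fixes $N_0$ pointwise, we may assume that $h\in\ov{\mathcal F}$.
\end{claim}

\begin{proof}
Let $\delta$ be a root lying neither in $N_0$ nor in $N_0^\perp$. Its projection $\delta'\ne0$ to $N_0^\perp\otimes\QQ$ satisfies
$$
q(\delta')=q(\delta)+\tfrac12\sum_{p\notin\ell}(\delta,e_p)^2 .
$$
The points $p\notin\ell$ for which $(\delta,e_p)$ is odd form a word of the dual of $\C_0$, and this dual has minimum weight four. So the sum is at least $4$, and it is at least $36$ if $\delta$ has divisibility three. Thus $q(\delta')\geq0$. It follows that $\delta$ has constant sign on the part of the positive cone orthogonal to $N_0$.

Let $h_1$ be the projection to $N_0^\perp\otimes\QQ$ of an ample class. It is positive on all simple roots outside $N_0$. Consider the group generated by the reflections in the roots orthogonal to $N_0$. Choose an element $w$ of it for which $(wh,h_1)$ is minimal. Then $wh$ is nonnegative on the simple roots in $N_0^\perp$, by minimality. It vanishes on those in $N_0$. It is positive on the others, by the previous paragraph.
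\end{proof}

Let $X$ be a birational model of $X_t$ on which $h$ is nef. The roots orthogonal to $h$ lie in $N$. The discriminant of $N$ is prime to three, and $\C$ has no word of weight four, so these roots are the $\pm e_p$. We are in the situation of Subsection \ref{config}, with $k=21$ and with code $\C$. We obtain
\begin{equation}\label{Y}
X\longrightarrow\ov X=Y/A\longleftarrow Y,\qquad A\cong(\ZZ/2)^9,\qquad H^2(Y,\QQ)=H^2(\ov X,\QQ)=T_\QQ .
\end{equation}

\subsection{Symmetries}

\begin{prop}\label{L34}
We have $\Aut_0(\ov X)=L_3(4)$, acting on the $E_p$ through its action on $\Pi$. No involution in this group has an eight-dimensional fixed component that meets $\ov X^{\reg}$.
\end{prop}

\begin{proof}
An element of $\Aut_0(\ov X)$ is a birational self-map of $X$ that permutes the $E_p$ and is the identity on $T$. So it acts trivially on the discriminant group of $N$. It therefore extends to the Niemeier lattice, fixing the three remaining roots, and gives an element of $L_3(4)\subset M_{24}$. By B), this homomorphism is injective.

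Conversely, an element of $L_3(4)$ acts on $N$, and extends to $\Lambda$ by the identity on $T$. The extension is an orientation preserving Hodge isometry. It fixes $mh-\sum e_p$, which lies in $\mathcal F$ for large $m$. By B) it comes from a birational map. This map fixes $h$, so it is regular on $\ov X$.

The involution $\iota$ of $\ov X_t$ acts trivially on $N_0^\perp\supset T$, so it defines an involution in $\Aut_0(\ov X)$. By Lemmas \ref{transfer} and \ref{iota}, it has no fixed component of the stated kind. All involutions of $L_3(4)$ are conjugate.
\end{proof}

\begin{prop}\label{lift}
The subgroup $A$ is not normal in $\Aut_0(Y)$.
\end{prop}

\begin{proof}
The field $K=\CC(Y_t)$ is the subfield of $\CC(Y)$ attached to $\C_0\subset\C$. Let $V$, $\widehat V$ and $\widehat V_t$ be the normalizations in $K$ of $\ov X$, $X$ and $X_t$. The varieties $\widehat V$ and $\widehat V_t$ are isomorphic in codimension one. There are birational morphisms $\widehat V\to V$ and $\widehat V_t\to Y_t$.

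The classes $h$ and $e_p$, $p\in\ell$, are orthogonal to $N_0$. So suitable multiples of them come from line bundles on $Y_t$, and $s$ preserves these line bundles. This has two consequences. First, $s$ acts regularly on $V=\operatorname{Proj}\bigoplus_mH^0(\widehat V,mh)$, preserving $h$. Second, $s$ preserves the divisor $\Delta_p\subset Y_t$ lying over $E_p$, for $p\in\ell$. Indeed, the corresponding divisor of $\widehat V$ is exceptional over $V$, so no multiple of it moves.

The field $\CC(Y)$ is generated over $K$ by quadratic extensions whose branch divisors on $Y_t$ are $\sum_{p\in I}\Delta_p$, for the even subsets $I\subset\ell$. By Lemma \ref{nodouble}, a quadratic extension of $K$ is determined by its branch divisor. So $s$ extends to an automorphism $\wt s$ of $\CC(Y)$. It is regular on $Y$, which is the normalization of $V$ in that field. It fixes $\sigma$ and $h$, so it belongs to $\Aut_0(Y)$ by (\ref{Y}). If $\wt s$ normalized $A$, then $s$ would normalize $A_0$, against Theorem \ref{extra}.
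\end{proof}

\section{The automorphism group}\label{group}

\begin{theorem}\label{main}
The variety $Y$ of {\rm(\ref{Y})} is a projective irreducible symplectic variety of dimension ten, with terminal singularities and $b_2(Y)=3$. Moreover
$$
\Aut_0(Y)\cong U_6(2).
$$
The reflections in this group are its $693$ transvections. The subgroup $A\cong(\ZZ/2)^9$ is the unipotent radical of the stabilizer of a maximal isotropic subspace, and $Y/A$ has a crepant resolution of type OG10.
\end{theorem}

\begin{proof}
The first sentence follows from Propositions \ref{isv} and \ref{h2}. Set $G=\Aut_0(Y)$, and let $P$ be the normalizer of $A$ in $G$. As $Y$ is the maximal abelian quasi-\'etale cover of $\ov X$, every automorphism of $\ov X$ lifts to $Y$. So $P/A=L_3(4)$ by Proposition \ref{L34}, and $P\neq G$ by Proposition \ref{lift}.

A nontrivial representation of $L_3(4)$ over $\FF_2$ has dimension at least nine, and a proper subgroup has index at least $21$ \cite{Atlas}, \cite{JLPW95}. We deduce three facts:
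\begin{itemize}
\item $A$ is an irreducible $P$-module;
\item the normal subgroups of $P$ are $1$, $A$ and $P$;
\item every $P$-orbit of nontrivial characters of $A$ has at least $21$ elements.
\end{itemize}

\begin{claim}\label{sylow}
$P$ contains the normalizer of a Sylow $2$-subgroup of $G$. In particular these subgroups have order $2^{15}$.
\end{claim}

Let $\rho\in P$ be a reflection, and let $W$ be an eight-dimensional component of its fixed locus. Suppose that the image of $W$ meets $\ov X^{\reg}$. The cover is \'etale there, so $\rho\notin A$, and the image of $\rho$ in $L_3(4)$ contradicts Proposition \ref{L34}. Hence $W$ lies over some $Z_p$. Then $\rho$ and $r_p$ have the same differential at a general point of $W$, so $\rho=r_p$.

Thus the reflections in a Sylow $2$-subgroup $P_2$ of $P$ are exactly the $r_p$, and they generate $A$. The normalizer of $P_2$ in $G$ is therefore contained in $P$. This forces $P_2$ to be a Sylow subgroup of $G$, and proves the Claim.

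\begin{claim}
$G$ is simple.
\end{claim}

Let $L$ be a minimal normal subgroup of $G$. Suppose that its order is odd. Then $L$ is an elementary abelian $l$-group for an odd prime $l$, and $L\cap P=1$. So $A$ has no nonzero fixed vector in $L$, and $L$ has rank at least $21$. On the other hand, by Koll\'ar and Zhuang \cite[Corollary 9]{KZ24}, an abelian $l$-group acting faithfully on a smooth projective $n$-fold has rank at most $\nu_l(\chi(\mathcal O))+\frac{l}{l-1}n$. For an equivariant resolution of $Y$ we have $n=10$ and $\chi(\mathcal O)=6$, so the rank is at most $16$. This is a contradiction.

Hence $L\cap P$ contains a nontrivial Sylow $2$-subgroup of $L$, and it equals $A$ or $P$. In the first case, $A$ is an abelian self-normalizing Sylow subgroup of $L$. By Burnside's theorem $L$ has a normal $2$-complement, which is trivial by minimality. Then $L=A$ is normal in $G$, which is false. In the second case, the Frattini argument and Claim \ref{sylow} give $G=LP=L$. This proves the Claim.

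\begin{claim}\label{degree}
A faithful projective representation of $P$, over an algebraically closed field of characteristic different from two, has dimension at least $21$.
\end{claim}

Commutators in the preimage $\widehat A$ of $A$ define an invariant alternating form on $A$. It vanishes, because $A$ is irreducible of odd dimension. So $\widehat A$ is diagonalizable. It has at least two distinct weights, and $L_3(4)$ permutes them. If two weights were fixed, their ratio would be a nontrivial invariant character of $A$. So some orbit has at least $21$ elements, which proves the Claim.

\smallskip
We now go through the finite simple groups, using their orders and $2$-ranks as listed in \cite{Atlas}, \cite{GLS98}.

{\bf 1)} \emph{Alternating groups.} By Claim \ref{degree} the degree is at least $21$. The order is then divisible by $2^{17}$, which is too much.

{\bf 2)} \emph{Sporadic groups.} Only the Thompson group has Sylow $2$-subgroups of order $2^{15}$. Its $2$-rank is five, so it does not contain $A$.

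{\bf 3)} \emph{Groups of Lie type in odd characteristic.} For a classical group, the natural module has dimension $n\ge21$ by Claim \ref{degree}. In the linear, unitary and orthogonal cases, diagonal sign changes give a subgroup of order at least $2^{n-3}$. In the symplectic case, a product of $n/2$ quaternion groups gives one of order $8^{n/2}/2$. These are too large.

The types $G_2$, ${}^2G_2$ and ${}^3D_4$ have representations of dimension at most eight, against Claim \ref{degree}. The type $F_4$ has $2$-rank at most five \cite{Gri91}. For the types $E_6$, ${}^2E_6$, $E_7$ and $E_8$ the order is divisible by $2^{17}$.

{\bf 4)} \emph{Groups of Lie type in characteristic two.} Those with Sylow $2$-subgroups of order $2^{15}$ are
$$
L_2(2^{15}),\qquad L_3(32),\qquad U_3(32),\qquad L_6(2),\qquad U_6(2).
$$
The first three have order prime to $5$, so they do not contain $P$. In $L_6(2)$, a subgroup containing a Sylow $2$-subgroup is parabolic, and does not have $L_3(4)$ as a composition factor.

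\smallskip
Therefore $G\cong U_6(2)$. By the Borel--Tits theorem, $P$ lies in a maximal parabolic subgroup. The only one of order divisible by $7$ is the stabilizer $2^9{:}L_3(4)$ of a maximal isotropic subspace. It has the same order as $P$, so it equals $P$, and $A$ is its unipotent radical. The orbits of $L_3(4)$ on $A\smallsetminus\{1\}$ have sizes $21$, $210$ and $280$, and the first consists of transvections. So the $r_p$ are transvections. Every reflection in $G$ is conjugate into $P$, and hence conjugate to some $r_p$ by the proof of Claim \ref{sylow}.
\end{proof}

\begin{rem}\label{known}
The smallest nontrivial complex representation of $U_6(2)$ has dimension $22$ \cite{Atlas}. A finite group of symplectic birational maps of a hyperk\"ahler manifold fixes a positive three-space in $H^2$. So if $b_2\le24$, such an action of $U_6(2)$ is trivial on $H^2$. For the known deformation types, the automorphisms acting trivially on $H^2$ form a solvable group (see \cite{MW17} and the references there). Hence $U_6(2)$ has no faithful symplectic action on any of them, even birationally.
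\end{rem}

\begin{rem}\label{sing}
By (\ref{fujiki}), $\prod_{p\in\ell}E_p^2\neq0$. So the five reflections $r_p$, $p\in\ell$, have eight-dimensional fixed components passing through a common point $y$. If $y$ were smooth, their product would act as $-1$ on its tangent space. But this product is trivial, since $\ell$ belongs to the dual of $\C$. So $Y$ is singular.
\end{rem}

\end{document}
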